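\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{axiom}{Axiom}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ccal}{\mathcal{C}}

\begin{document}
\title{Independent random utility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the additive random utility model with i.i.d.\ shocks of unspecified distribution, on the domain of menus in which several options may be of the same type. The Block--Marschak inequalities and one family of quadratic inequalities, \textit{conditional association}, are necessary and sufficient for independent random utility. Under a solvability condition, a multi-option version of the quadruple condition then yields additivity and identical shocks. We also characterize the quantal response functions generated by i.i.d.\ payoff disturbances, and show that logit is the only control cost model that is a random utility model.
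\end{abstract}

\section{Introduction}

We give necessary and sufficient conditions for choice probabilities to be those of an agent who maximizes $v(x)+\varepsilon$, where the shocks $\varepsilon$ are independent and identically distributed across options. Neither $v$ nor the distribution of the shocks is known to the observer. We also give such conditions for the larger class in which utilities are only required to be independent.

The i.i.d.\ model goes back to \citet{Th}. It contains logit and independent probit, and it is the usual specification of structural quantal response equilibrium \citep{MP}. The problem of identifying its behavioral content dates from the early work on random utility \citep{BM,LS}; see \citet{St} for a recent account of the field. The neighboring problems have been solved. \citet{Fa} characterized random utility with arbitrary dependence. \citet{DZ} did so for additive shocks with arbitrary dependence and observed payoffs. \citet{De} characterized the pairwise probabilities that are increasing functions of utility differences. For Gumbel shocks the answer is the choice axiom of \citet{Lu} \citep{Mc,Ye}. For independence with an unspecified distribution, there are necessary inequalities \citep{ST} and results on pairwise choice among a few alternatives \citep{Su}. To our knowledge, neither the independent model nor the i.i.d.\ model has been characterized for menus of arbitrary size.

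The obstacle is that independence is a property of the joint distribution of utilities, and choices do not reveal this distribution. They do not show, for instance, the probability that $a$ is preferred to $b$ and, at the same time, $c$ is preferred to $d$.

Our way around this obstacle resembles an argument of \citet[Proposition 2]{VB}. They evaluate a given distribution of shocks at auxiliary payoffs at which some actions are tied. Tied actions must be chosen equally often. This fixes the probabilities of certain events and restricts behavior at payoffs without ties. They use the argument to show that monotone random disturbances cannot generate all payoff monotone behavior. We let the number of tied options grow without bound. The rank of an option among its own replicas is uniformly distributed, so the replicas form a scale against which every other option can be measured. It turns out that utilities can be taken to be independent exactly when these measurements are totally ordered.

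Accordingly, our menus are finite lists of options, several of which may be of the same type. This is the natural domain when options are described by their characteristics or by their payoffs, and it is the one on which \citet{Ye} studies uniform expansions of a menu. Working with a fixed set of distinct alternatives has a cost: even with three of them, no finite system of polynomial inequalities describes the i.i.d.\ model (Proposition~\ref{P:three}).

Our first result is that independent random utility is characterized by the Block--Marschak inequalities and \textit{conditional association} (Theorem~\ref{T:ind}). The latter says that, whatever is known about the performance of an option against some of its rivals, beating one further rival is not bad news about beating another. When payoffs are observed, translation invariance and two limit conditions on pairwise choice complete the characterization of i.i.d.\ shocks (Theorem~\ref{T:obs}). When utility is not observed, a single monotonicity axiom does so on solvable domains (Theorem~\ref{T:main}). The same method shows that logit is the only control cost model consistent with random utility (Theorem~\ref{T:cost}).

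Conditional association is adapted from item response theory, where it was introduced by \citet{HR}. \citet{EJ} use it, together with a limit condition, to characterize monotone models with one latent trait. Their result is the closest precedent for the first step of our Lemma~\ref{L:chain}. A choice problem has a separate latent variable model for each option, however, and one must prove that all of them live on a common scale. We derive this from the fact that choice probabilities add up to one. The passage from a common scale to a location family is in the spirit of \citet{Le}.

Sec.~\ref{S:model} contains the model and the axioms, and Sec.~\ref{S:ex} illustrates them. Sec.~\ref{S:res} states the results. Sec.~\ref{S:disc} discusses their scope. Proofs are in the Appendix.

\section{Model}\label{S:model}

There is a nonempty set $X$ of \textit{types}. A \textit{menu} is a finite nonempty list of types. Each entry is a separate option, and repetitions are allowed. A \textit{choice rule} $\rho$ assigns to each menu a probability distribution on its entries, in such a way that permuting the entries permutes the probabilities. We write $\rho(x\mid y_1,\dots,y_n)$ for the probability of the first entry in the menu $(x,y_1,\dots,y_n)$, and call the other entries its \textit{rivals}. Thus $\rho(x\mid y)+\rho(y\mid x)=1$ and $\rho(x\mid x)=1/2$. An option with no rivals has probability one.

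\begin{definition}
The rule $\rho$ is an \textit{independent random utility rule} if there are continuous distribution functions $(F_x)_{x\in X}$ on $\R$ such that, for each menu,
\begin{equation}\label{E:ind}
\rho(x\mid y_1,\dots,y_n)=\int\prod_{j=1}^nF_{y_j}(t)\,dF_x(t).
\end{equation}
It has an \textit{i.i.d.\ representation} $(v,F)$ if this holds with $F_x(t)=F(t-v(x))$, where $v:X\to\R$ and $F$ is a continuous distribution function.
\end{definition}

Fix $x$ and a list of rivals $y=(y_1,\dots,y_n)$. For $R\subseteq\{1,\dots,n\}$, let $y_R$ be the corresponding sublist. The \textit{Block--Marschak numbers} are
\[
\beta(S):=\sum_{S\subseteq R\subseteq\{1,\dots,n\}}(-1)^{|R\setminus S|}\rho(x\mid y_R),\qquad S\subseteq\{1,\dots,n\}.
\]
By M\"obius inversion they add up to one. In a random utility model, $\beta(S)$ is the probability that $S$ is exactly the set of rivals that $x$ beats.

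\begin{axiom}[Block--Marschak inequalities]\label{A:bm}
For each $x$, each list of rivals, and each $S$, $\beta(S)\geq0$.
\end{axiom}

By \citet{Fa}, this axiom holds if and only if, for each menu, choices from its sublists are generated by a random ranking of its entries.

For a collection $E$ of subsets of $\{1,\dots,n\}$, let $\beta(E):=\sum_{S\in E}\beta(S)$. Let $I_j$ be the collection of the subsets that contain $j$. We say that $E$ \textit{ignores $j$ and $k$} if whether $S\in E$ depends only on $S\setminus\{j,k\}$.

\begin{axiom}[Conditional association]\label{A:ca}
For each $x$, each list of rivals, each $j\neq k$, and each $E$ that ignores $j$ and $k$,
\[
\beta(E\cap I_j\cap I_k)\,\beta(E)\geq\beta(E\cap I_j)\,\beta(E\cap I_k).
\]
\end{axiom}

Each instance is a quadratic inequality in finitely many choice probabilities. The simplest one is $\rho(x\mid y,z)\geq\rho(x\mid y)\rho(x\mid z)$, a case of the multiplicative inequality of \citet{ST}.

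The last axiom measures the gain from replacing an option by the probability with which the replacement is chosen over it. An option that gains at least as much as each of its rivals should not be chosen less often.

\begin{axiom}[Gain monotonicity]\label{A:gm}
If $\rho(x_0'\mid x_0)\geq\rho(x_j'\mid x_j)$ for each $j=1,\dots,n$, then $\rho(x_0'\mid x_1',\dots,x_n')\geq\rho(x_0\mid x_1,\dots,x_n)$.
\end{axiom}

For $n=1$ this is the quadruple condition used by \citet{De}. As in that paper, the construction of a cardinal utility requires enough types.

\begin{definition}
The rule $\rho$ is \textit{solvable} if for each $x\in X$ and each $p\in(0,1)$ there is $y\in X$ with $\rho(y\mid x)=p$.
\end{definition}

\section{The axioms and familiar choice models}\label{S:ex}

The following examples show what each axiom excludes. All three rules are solvable.

\begin{example}[Unequal variances]
Let $X=\R\times\{1,2\}$. An option of type $(m,s)$ has normally distributed utility with mean $m$ and standard deviation $s$, independently of the other options. Axioms~\ref{A:bm} and~\ref{A:ca} hold. Let $a=(0,1)$ and $b=(0,2)$. Since $\rho(a\mid b)=1/2$, Axiom~\ref{A:gm} requires $\rho(b\mid a,a)\leq\rho(a\mid a,a)=1/3$. However, $\rho(b\mid a,a)=1/4+\arcsin(4/5)/(2\pi)>1/3$. $\qed$
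\end{example}

\begin{example}[Logit with random precision]\label{Ex:mix}
Let $X=\R$, and let $\rho$ be the average of the logit rules with precisions $1$ and $2$. This is a random utility rule. Its probabilities are increasing functions of payoff differences, so it satisfies Axioms~\ref{A:bm} and~\ref{A:gm}. It violates Axiom~\ref{A:ca}, as we verify after Lemma~\ref{L:chain}. $\qed$
\end{example}

\begin{example}[Control costs]
Let $X=\R$. Suppose that the agent chooses $p$ in the simplex to maximize $\sum_ip_ix_i+\sum_i\log p_i$. The probability of an option is again increasing in its payoff advantage over each rival, so Axiom~\ref{A:gm} holds. Axiom~\ref{A:bm} fails (Theorem~\ref{T:cost}). $\qed$
\end{example}

Our axioms involve menus of all sizes. One may hope that a finite list of inequalities would do if attention is confined to a few distinct options. The next proposition shows that it would not. The inequality of \citet[Proposition 2]{VB} bounds by $1/3$ the probability of the middle one of three actions when the upper payoff gap exceeds the lower one. We refine this bound for i.i.d.\ shocks and equal gaps.

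\begin{proposition}\label{P:three}
Let $q\in(1/2,1]$. If $\rho$ has an i.i.d.\ representation and $\rho(a\mid b)=\rho(b\mid c)=q$, then
\[
\rho(b\mid a,c)\leq\tfrac43\,q(1-q).
\]
Some such rule attains equality if and only if $1/(2q-1)$ is an integer. Hence the choice probabilities that i.i.d.\ representations generate on the subsets of three distinct options do not form a semialgebraic set.
\end{proposition}

\section{Results}\label{S:res}

\subsection{Representation by independent utilities}

\begin{theorem}\label{T:ind}
Let $X$ be finite or countably infinite. Then $\rho$ is an independent random utility rule if and only if it satisfies Axioms~\ref{A:bm} and~\ref{A:ca}.
\end{theorem}

For an arbitrary $X$, it follows that the two axioms hold if and only if $\rho$ is an independent random utility rule on each countable set of types.

The proof rests on two lemmas, which hold for every $X$. Let $\Omega:=[0,1]^X$, with the product topology and the pointwise order. Let $\mathbf0$ and $\mathbf1$ be its least and greatest elements. One can think of $\xi\in\Omega$ as the record of an option against a large population of rivals: $\xi(y)$ is the fraction of the rivals of type $y$ that it beats. We write $\partial_y$ for the derivative with respect to $\xi(y)$.

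\begin{lemma}\label{L:moment}
Suppose that Axiom~\ref{A:bm} holds. For each $x\in X$ there is a unique Radon probability measure $\Pi_x$ on $\Omega$ such that, for each list of rivals,
\begin{equation}\label{E:moment}
\rho(x\mid y_1,\dots,y_n)=\int\prod_{j=1}^n\xi(y_j)\,d\Pi_x(\xi).
\end{equation}
For each finite $T\subseteq X$ and each continuously differentiable function $g$ of the coordinates in $T$,
\begin{equation}\label{E:flow}
\sum_{x\in T}\int\partial_xg\,d\Pi_x=g(\mathbf1)-g(\mathbf0).
\end{equation}
In particular, $\xi(x)$ is uniformly distributed on $[0,1]$ under $\Pi_x$.
\end{lemma}

Let $\Ccal$ be the union of the supports of the measures $\Pi_x$.

\begin{lemma}\label{L:chain}
Suppose that Axioms~\ref{A:bm} and~\ref{A:ca} hold. Then $\Ccal$ is a chain: for each $\xi,\zeta\in\Ccal$, either $\xi\leq\zeta$ or $\zeta\leq\xi$.
\end{lemma}

Position along this chain will be the realized utility of an option. In Example~\ref{Ex:mix} there is no such chain. There, $\Pi_0$ is the law of $y\mapsto\exp(-te^{\theta y})$, where $t$ is standard exponential and $\theta$ is independent of $t$ and uniform on $\{1,2\}$. The two functions with $t=1$ belong to the support and cross at $y=0$. Thus that rule violates Axiom~\ref{A:ca}.

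\subsection{Representation by i.i.d.\ disturbances of observed payoffs}

When $X=\R$ and a type is a payoff, a choice rule is a family of quantal response functions, one for each number of actions. \citet{GHP} impose qualitative properties on these functions, and \citet{HHK} show that disturbances of unrestricted distribution place no restriction on behavior in a given game. The next theorem identifies the families that come from i.i.d.\ disturbances.

\begin{theorem}\label{T:obs}
Let $X=\R$. Then $\rho$ has an i.i.d.\ representation with $v(x)=x$ if and only if it satisfies Axioms~\ref{A:bm} and~\ref{A:ca} and the following conditions.
\begin{enumerate}
\item Adding a constant to all entries of a menu does not change the choice probabilities.
\item $\rho(\delta\mid0)\to1/2$ as $\delta\downarrow0$, and $\rho(\delta\mid0)\to1$ as $\delta\to\infty$.
\end{enumerate}
The distribution $F$ is unique up to translation.
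\end{theorem}

The theorem covers every continuous distribution of shocks. It requires no density, moments, or condition on the support.

\subsection{Representation by i.i.d.\ disturbances of unobserved utilities}

Our main result refers only to choice probabilities on an abstract set of types.

\begin{theorem}\label{T:main}
The following statements are equivalent.
\begin{enumerate}
\item $\rho$ is solvable and satisfies Axioms~\ref{A:bm}, \ref{A:ca}, and~\ref{A:gm}.
\item $\rho$ has an i.i.d.\ representation $(v,F)$ in which $v(X)=\R$ and the difference of two independent shocks has full support.
\end{enumerate}
The function $v$ is unique up to a positive affine transformation. Given $v$, the distribution $F$ is unique up to translation.
\end{theorem}

The support condition says that pairwise probabilities are strictly increasing in utility differences. It holds whenever the support of $F$ contains a half-line, as it does for normal, Gumbel, exponential, and Pareto shocks.

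\subsection{Control costs}

Let $X=\R$. A \textit{control cost} is a strictly convex, continuously differentiable function $c$ on $(0,1)$ whose derivative $h$ tends to $-\infty$ at zero. The associated rule maximizes $\sum_i(p_ix_i-c(p_i))$ over the simplex. For a menu with at least two entries, it is the unique probability vector such that, for some multiplier $\lambda$,
\begin{equation}\label{E:foc}
h(p_i)=x_i-\lambda\quad\text{for each }i.
\end{equation}
This class includes the costs of \citet{vD} and the entropy cost, which gives logit. It is the additive perturbed utility model of \citet{FIS}.

Particular costs are known to be incompatible with random utility. \citet{HS} prove this for the logarithmic cost and \citet{KT} for Tsallis entropies, in both cases with additive shocks. \citet{FIS} give an example that violates the Block--Marschak inequalities. The following theorem decides the question for every cost. It assumes neither independence nor additivity of the shocks.

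\begin{theorem}\label{T:cost}
A control cost rule satisfies Axiom~\ref{A:bm} if and only if it is a logit rule.
\end{theorem}

\citet[Lemma 2]{VB} show that control costs can fit any interior payoff monotone behavior in a fixed game. By Theorem~\ref{T:cost}, a cost that is held fixed across payoffs and numbers of actions can be read as a model of random tastes only if it is entropy.

\section{Discussion and concluding remarks}\label{S:disc}

Each assumption of the i.i.d.\ model has its own observable counterpart. Maximization of a random utility corresponds to the Block--Marschak inequalities. Independence adds conditional association. Additivity with a common distribution adds gain monotonicity. The proof of Lemma~\ref{L:chain} uses conditional association only for menus with two types, so among rules that satisfy Axiom~\ref{A:bm} every failure of independence can be detected in such a menu.

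The results depend on the domain. They concern rules defined on all finite lists, and they do not provide a finite test for data on a fixed set of distinct options. Proposition~\ref{P:three} explains why such a test cannot resemble Falmagne's. Exact replicas can be dispensed with when $X$ is a metric space without isolated points and $\rho$ is continuous on $X^n$ for each $n$. Lists of distinct types are then dense, and Axioms~\ref{A:bm} and~\ref{A:ca}, being weak inequalities, need only be imposed on them. Finally, Theorem~\ref{T:main} uses solvability. We have not characterized additivity when the range of the unobserved utility is bounded.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{L:moment}]
We use the multivariate Hausdorff moment theorem \citep{HiS}. Let $T$ be finite, $\N=\{0,1,\dots\}$, and $m:\N^T\to\R$ with $m(0)=1$. The theorem states that $m$ is the moment sequence of a probability measure on $[0,1]^T$, necessarily unique, if and only if for each $n,k\in\N^T$,
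\begin{equation}\label{E:haus}
\sum_{0\leq l\leq k}\ \prod_{y\in T}(-1)^{l_y}\binom{k_y}{l_y}\,m(n+l)\geq0.
\end{equation}

Fix $x$ and a finite $T\subseteq X$. Let $m_x(n)$ be the probability of an option of type $x$ that faces $n_y$ rivals of each type $y\in T$. Consider a list with $n_y+k_y$ rivals of each type $y$, and let $S$ contain $n_y$ of them for each $y$. The left side of (\ref{E:haus}) for $m_x$ is $\beta(S)$, which is nonnegative. We obtain a measure on $[0,1]^T$ for each $T$, and these measures are consistent by uniqueness. They define a positive normalized linear functional on the continuous functions of finitely many coordinates. Polynomials are dense in $C(\Omega)$ by the Stone--Weierstrass theorem. The Riesz representation theorem therefore gives a unique Radon probability measure $\Pi_x$ satisfying (\ref{E:moment}).

Let $g(\xi)=\prod_{y\in T}\xi(y)^{n_y}$ with $n\neq0$. By (\ref{E:moment}), $\int\partial_xg\,d\Pi_x$ is the total probability of the options of type $x$ in the menu that has $n_y$ options of each type $y$. These probabilities add up to $1=g(\mathbf1)-g(\mathbf0)$. For constant $g$, both sides of (\ref{E:flow}) are zero. Thus (\ref{E:flow}) holds for polynomials, and hence for all $g\in C^1([0,1]^T)$, in which polynomials are dense. Taking $T=\{x\}$ gives $\int g'(\xi(x))\,d\Pi_x=\int_0^1g'(t)\,dt$, so $\xi(x)$ is uniform.
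\end{proof}

Substituting (\ref{E:moment}) in the definition of $\beta$ yields
\begin{equation}\label{E:bern}
\beta(S)=\int\prod_{j\in S}\xi(y_j)\prod_{j\notin S}(1-\xi(y_j))\,d\Pi_x(\xi).
\end{equation}
That is, $\beta$ is the law of the set obtained by drawing $\xi$ from $\Pi_x$ and then including each rival $j$ independently with probability $\xi(y_j)$.

\begin{proof}[Proof of Lemma~\ref{L:chain}]
Fix distinct types $x,y$ and numbers $a,b\in(0,1)$. Define the open sets
\[
Q^+:=\{\xi:\xi(x)<a,\ \xi(y)>b\},\qquad Q^-:=\{\xi:\xi(x)>a,\ \xi(y)<b\}.
\]

\textit{Step 1: $\Pi_x(Q^+)=0$ or $\Pi_x(Q^-)=0$.} Suppose not. Let $\pi$ be the law of $(s,t):=(\xi(x),\xi(y))$ under $\Pi_x$. Its support contains points $u$ and $w$ with $u_1<w_1$ and $u_2>w_2$. Let $\kappa:=(w_1-u_1)(u_2-w_2)>0$.

For small $\eta>0$, take disjoint squares centered at $u$ and $w$, with sides at most $\eta$ and $\pi$-null boundaries. Both have positive mass. Since $s$ is uniform, we can intersect the heavier square with a half-plane $\{s\leq r\}$ so that the two sets have equal mass. Let $O$ be their union. Its boundary is $\pi$-null. Conditional on $O$, the covariance of $s$ and $t$ is the sum of two terms. The first is one quarter of the product of the differences between the means of $s$, and of $t$, on the two sets. The second is the average of the covariances within the two sets, which is at most $\eta^2$ in absolute value. The sum tends to $-\kappa/4$ as $\eta\to0$. Fix $\eta$ for which it is negative.

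Now let $x$ face $N+1$ rivals of type $x$ and $N+1$ of type $y$. Single out a rival $j$ of type $x$ and a rival $k$ of type $y$. Let $E_N$ be the collection of sets $S$ for which the fractions of the remaining rivals of types $x$ and $y$ that belong to $S$ form a point of $O$. Then $E_N$ ignores $j$ and $k$. Let $g_N(s,t)$ be the probability of $E_N$ given $\xi$. By (\ref{E:bern}), Axiom~\ref{A:ca} states that
\[
\int g_N\,st\,d\pi\int g_N\,d\pi\geq\int g_N\,s\,d\pi\int g_N\,t\,d\pi.
\]
By the law of large numbers, $g_N$ converges to the indicator of $O$ at every point off the boundary of $O$. By bounded convergence, the covariance of $s$ and $t$ conditional on $O$ is nonnegative. This is a contradiction.

\textit{Step 2: if $Q\in\{Q^+,Q^-\}$ and $\Pi_x(Q)=0$, then $\Pi_z(Q)=0$ for each $z\in X$.} Let
\[
g(\xi):=\begin{cases}(\xi(x)-a)^2(\xi(y)-b)^2&\text{if }\xi\in Q,\\0&\text{otherwise.}\end{cases}
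\]
This function is continuously differentiable. It vanishes outside $Q$ together with its derivatives, and $g(\mathbf0)=g(\mathbf1)=0$. By (\ref{E:flow}) with $T=\{x,y\}$, $\int\partial_yg\,d\Pi_y=0$. The derivative $\partial_yg$ is nonzero and has constant sign on $Q$. Thus $\Pi_y(Q)=0$.

For $z\notin\{x,y\}$, apply (\ref{E:flow}) to $\xi(z)g(\xi)$ with $T=\{x,y,z\}$. The terms for $x$ and $y$ vanish, so $\int g\,d\Pi_z=0$. Since $g>0$ on $Q$, $\Pi_z(Q)=0$.

\textit{Step 3.} Suppose that $\xi,\zeta\in\Ccal$ are not comparable. Then there are $x,y,a,b$ with $\xi(x)<a<\zeta(x)$ and $\xi(y)>b>\zeta(y)$. Thus $\xi\in Q^+$ and $\zeta\in Q^-$. By Steps 1 and 2, one of these open sets is null for every $\Pi_z$, and so is disjoint from $\Ccal$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ind}]
Suppose that (\ref{E:ind}) holds; this direction does not use countability. Draw independent utilities for the entries of a menu, and let $U$ be that of the first entry. By inclusion and exclusion, $\beta$ is the law of the set of rivals with utility below $U$. Axiom~\ref{A:bm} follows.

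Let $E$ ignore $j$ and $k$. If $\beta(E)=0$, both sides of the inequality in Axiom~\ref{A:ca} are zero. Otherwise, note that $E$, $I_j$, and $I_k$ are independent given $U$. Thus the covariance of the indicators of $I_j$ and $I_k$ conditional on $E$ equals that of $F_{y_j}(U)$ and $F_{y_k}(U)$ conditional on $E$. Two nondecreasing functions of one random variable have nonnegative covariance. Axiom~\ref{A:ca} follows.

Conversely, suppose that the axioms hold. By Lemma~\ref{L:chain}, $\Ccal':=\Ccal\cup\{\mathbf0,\mathbf1\}$ is a chain. Choose weights $c_y>0$ with $\sum_{y\in X}c_y=1$, and let $s(\xi):=\sum_yc_y\xi(y)$. If $\xi,\zeta\in\Ccal'$ and $s(\xi)\leq s(\zeta)$, then $\xi\leq\zeta$, and for each $y$,
\[
0\leq\zeta(y)-\xi(y)\leq(s(\zeta)-s(\xi))/c_y.
\]
Thus $F_y(s(\xi)):=\xi(y)$ defines a nondecreasing Lipschitz function on $s(\Ccal')$, with $F_y(0)=0$ and $F_y(1)=1$. Extend it by continuity to the closure of this set, linearly across the gaps, and as a constant on each side of $[0,1]$. The result is a continuous distribution function.

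Under $\Pi_x$, the variable $F_x(s)=\xi(x)$ is uniform. For each $t$,
\[
\{F_x(s)<F_x(t)\}\subseteq\{s\leq t\}\subseteq\{F_x(s)\leq F_x(t)\}.
\]
Hence $s$ has distribution function $F_x$ under $\Pi_x$. Since $\xi(y)=F_y(s)$ almost surely, (\ref{E:moment}) becomes (\ref{E:ind}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:obs}]
The axioms are necessary by the preceding proof. Condition 1 is clearly necessary. So is condition 2, because the difference of two independent shocks is symmetric and has no atoms.

Suppose that the axioms and both conditions hold. Let $D(\delta):=\rho(\delta\mid0)$. Then $\rho(x\mid y)=D(x-y)$ and $D(-\delta)=1-D(\delta)$. By condition 1 and uniqueness in Lemma~\ref{L:moment}, $\Pi_{x+t}$ is the image of $\Pi_x$ under the map $\xi\mapsto\xi(\cdot-t)$. Thus the chain $\Ccal$ is closed under translations. Call $\xi\in\Ccal$ \textit{proper} if it takes some value in $(0,1)$. By uniformity, $\Pi_x$-almost every element of $\Omega$ is a proper element of $\Ccal$.

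\textit{Step 1: each proper $\xi$ is nonincreasing, with limits $1$ at $-\infty$ and $0$ at $+\infty$.} Draw $\zeta$ from $\Pi_x$. With probability $1-\xi(x)$ we have $\zeta(x)>\xi(x)$, and hence $\zeta\geq\xi$. Thus, for each $x$ and $y$,
\[
(1-\xi(x))\,\xi(y)\leq\int\zeta(y)\,d\Pi_x(\zeta)=D(x-y).
\]
Choose $z$ with $\xi(z)\in(0,1)$. Then
\[
\xi(y)\leq\frac{D(z-y)}{1-\xi(z)}\qquad\text{and}\qquad1-\xi(x)\leq\frac{D(x-z)}{\xi(z)}.
\]
Condition 2 gives the two limits. For $\delta>0$, the functions $\xi$ and $\xi(\cdot+\delta)$ belong to $\Ccal$ and are therefore comparable. If $\xi(\cdot+\delta)\geq\xi$, then $\xi(z+k\delta)\geq\xi(z)>0$ for each $k\in\N$, contrary to the limit at $+\infty$. Thus $\xi(\cdot+\delta)\leq\xi$.

\textit{Step 2: each proper $\xi$ is continuous.} For $y\in\R$ and $\delta>0$,
\[
D(\delta)-\tfrac12=\tfrac12-D(-\delta)=\int(\zeta(y)-\zeta(y+\delta))\,d\Pi_y(\zeta).
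\]
By Step 1 the integrand is almost surely nonnegative. If $\zeta\in\Ccal$ and $\xi(y+\delta)<\zeta(y)<\xi(y)$, then $\zeta\leq\xi$, so the integrand is at least $\zeta(y)-\xi(y+\delta)$. Since $\zeta(y)$ is uniform,
\[
D(\delta)-\tfrac12\geq\tfrac12\,(\xi(y)-\xi(y+\delta))^2.
\]
By condition 2, $\xi$ is uniformly continuous.

\textit{Step 3: the representation.} Fix a proper $\xi^0$ and let $F(t):=\xi^0(-t)$. By Steps 1 and 2, $F$ is a continuous distribution function. For each $t$, the function $y\mapsto F(t-y)$ belongs to $\Ccal$.

Fix $x$. There are only countably many values that $F$ takes more than once. Thus, for $\Pi_x$-almost every $\zeta$, there is a unique $e$ with $F(e)=\zeta(x)$. Since $\zeta(x)$ is uniform, $e$ has distribution function $F$. If $e'<e<e''$, then $F(e')<\zeta(x)<F(e'')$. Because $\Ccal$ is a chain, this comparison at $x$ implies
\[
F(x+e'-y)\leq\zeta(y)\leq F(x+e''-y)\quad\text{for each }y.
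\]
Letting $e'$ and $e''$ tend to $e$ gives $\zeta(y)=F(x+e-y)$ for each $y$. By (\ref{E:moment}),
\[
\rho(x\mid y_1,\dots,y_n)=\int\prod_{j=1}^nF(x+e-y_j)\,dF(e),
\]
which is the desired representation.

Finally, suppose that $G$ also represents $\rho$. By uniqueness in Lemma~\ref{L:moment}, $\Pi_0$ is the law of $y\mapsto G(e-y)$ when $e$ is drawn from $G$. By Step 3, it is concentrated on the functions $y\mapsto F(t-y)$. Thus $G$ is a translate of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that statement 2 holds. Axioms~\ref{A:bm} and~\ref{A:ca} follow as before. We have $\rho(x\mid y)=D(v(x)-v(y))$, where $D$, the distribution function of the difference of two shocks, is an increasing bijection from $\R$ to $(0,1)$. Since $v(X)=\R$, $\rho$ is solvable. The hypothesis of Axiom~\ref{A:gm} implies $v(x_0')-v(x_j')\geq v(x_0)-v(x_j)$ for each $j$. The conclusion follows from
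\[
\rho(x_0\mid x_1,\dots,x_n)=\int\prod_{j=1}^nF(e+v(x_0)-v(x_j))\,dF(e).
\]

For the converse we use the theorem of \citet{De}. It assumes that $\rho(a\mid b)+\rho(b\mid a)=1$; that $\rho(a\mid b)\geq\rho(c\mid d)$ if and only if $\rho(a\mid c)\geq\rho(b\mid d)$; and that whenever $\rho(b\mid a)\leq p\leq\rho(c\mid a)$ there is $d$ with $\rho(d\mid a)=p$. It concludes that there is $v:X\to\R$, unique up to a positive affine transformation, such that
\[
\rho(a\mid b)\geq\rho(c\mid d)\iff v(a)-v(b)\geq v(c)-v(d).
\]
The second hypothesis is Axiom~\ref{A:gm} for $n=1$, applied once in each direction. The third follows from solvability if $p\in(0,1)$. If $p=0$ or $p=1$, take $d=b$ or $d=c$, respectively. Thus $\rho(x\mid y)=D(v(x)-v(y))$, where $D$ is strictly increasing on $H:=V-V$ and $V:=v(X)$.

We claim that $V=\R$. If $\delta\in H$ and $D(\delta)\in(0,1)$, solvability implies $V+\delta\subseteq V$. There is such a $\delta>0$, so $H$ has no largest element. Hence $D<1$ and, by symmetry, $D>0$. It follows that $V+H\subseteq V$. Thus $H$ is a subgroup of $\R$, $V$ is a coset of $H$, and $D$ is an increasing bijection from $H$ to $(0,1)$. Since $H$ has no least positive element, it is dense in $\R$. If some $t$ were not in $H$, the images of $H\cap(-\infty,t)$ and $H\cap(t,\infty)$ would split $(0,1)$ into a lower set with no maximum and an upper set with no minimum, both nonempty. This is impossible. Thus $H=V=\R$, and $D$ is continuous with limit $1$ at $+\infty$.

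If $v(x_j')-v(x_j)$ does not depend on $j$, two applications of Axiom~\ref{A:gm} give $\rho(x_0'\mid x_1',\dots,x_n')=\rho(x_0\mid x_1,\dots,x_n)$. Thus $\rho$ depends on types only through $v$, and the induced rule on $\R$ satisfies conditions 1 and 2 of Theorem~\ref{T:obs}. It inherits Axioms~\ref{A:bm} and~\ref{A:ca}. That theorem provides $F$, unique up to translation. The difference of two shocks has the strictly increasing distribution function $D$, so it has full support. Every representation as in statement 2 satisfies the displayed equivalence, so the uniqueness of $v$ follows from Debreu's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cost}]
A logit rule has an i.i.d.\ representation with Gumbel shocks, so it satisfies Axiom~\ref{A:bm}.

Conversely, suppose that the axiom holds. Fix $s\in(0,1/2)$ and an integer $k\geq2$. Let
\[
x:=h(1-2s),\qquad y:=h(s),\qquad z:=h(s/k).
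\]
Consider three lists of rivals for $x$: two copies of $y$; one copy of $y$ and $k$ of $z$; and $2k$ copies of $z$. In each case (\ref{E:foc}) is solved with $\lambda=0$, and $x$ has probability $1-2s$. By (\ref{E:moment}),
\[
\int\bigl(\xi(y)-\xi(z)^k\bigr)^2\,d\Pi_x=(1-2s)-2(1-2s)+(1-2s)=0.
\]
Thus $\xi(y)=\xi(z)^k$ almost surely. Replacing a rival $y$ by $k$ rivals $z$ therefore leaves the probability of $x$ unchanged in every menu.

Fix $r\in(0,1)$ and let $\lambda:=h(s)-h(r)$. As $s\uparrow1/2$, $x-\lambda\to-\infty$. For $s$ close enough to $1/2$, there is thus $p\in(0,1-r)$ with $h(p)=x-\lambda$. Let $w:=\lambda+h(1-r-p)$. In the menu $(x,y,w)$, the multiplier is $\lambda$ and the probabilities are $p$, $r$, and $1-r-p$.

Replace $y$ by $k$ copies of $z$. The probability of $x$ is still $p$, so the multiplier is still $\lambda$, and the probability of $w$ is unchanged. Each copy of $z$ then has probability $r/k$. By (\ref{E:foc}),
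\[
h(r)-h(r/k)=h(s)-h(s/k).
\]
Letting $s\uparrow1/2$ shows that $a_k:=h(r)-h(r/k)$ does not depend on $r\in(0,1)$. Set $a_1:=0$. For $1\leq j<k$,
\[
h(rj/k)-h(r)=a_j-a_k.
\]
By continuity, $\ell(t):=h(tr)-h(r)$ is independent of $r$ for each $t\in(0,1)$. The function $\ell$ is continuous and negative, and $\ell(tt')=\ell(t)+\ell(t')$. Hence $\ell(t)=\alpha\log t$ for some $\alpha>0$, and $h(r)-\alpha\log r$ is constant. By (\ref{E:foc}), $p_i$ is proportional to $e^{x_i/\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:three}]
Let $\mu$ be the law of a shock, $d:=v(a)-v(b)$, and $d':=v(b)-v(c)$. Both differences are positive. Option $b$ is chosen when $\varepsilon_b-\varepsilon_a>d$ and $\varepsilon_c-\varepsilon_b<d'$. The events $\{\varepsilon_c-\varepsilon_b<d'\}$ and $\{\varepsilon_c-\varepsilon_b<d\}$ are nested and both have probability $q$. We may therefore replace $d'$ by $d$.

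Say that two shocks are \textit{linked} if they differ by less than $d$. This has probability $\theta:=2q-1$. Let $P_2$ and $P_3$ be the probabilities that three independent shocks have exactly two and exactly three links.

Condition on their ordered values $t_1<t_2<t_3$. Almost surely no two of them differ by exactly $d$. The six assignments to $a,b,c$ are equally likely, and the number at which $b$ is chosen is
\[
\mathbf1\{t_3-t_1>d\}+\mathbf1\{t_3-t_2>d\}+\mathbf1\{t_2-t_1>d,\ t_3-t_2<d\}.
\]
This is $0$ if there are three links, $1$ if there are two, and $2$ otherwise. Thus $\rho(b\mid a,c)=1/3-P_3/3-P_2/6$.

Let $L(t):=(t-d,t+d)$. The probability that the first shock is linked to both of the others is $P_3+P_2/3=\int\mu(L(t))^2\,d\mu(t)\geq\theta^2$. Hence
\[
\rho(b\mid a,c)=\frac13-\frac13\int\mu(L(t))^2\,d\mu(t)-\frac{P_2}{18}\leq\frac{1-\theta^2}{3}=\frac43\,q(1-q).
\]

Suppose that equality holds. Then $\mu(L(t))=\theta$ for almost every $t$, and $P_2=0$. The latter implies that, for almost every pair $(t,t')$, the sets $L(t)$ and $L(t')$ are equal up to null sets if $t$ and $t'$ are linked, and disjoint up to null sets otherwise. Draw an infinite i.i.d.\ sequence $(t_i)$ from $\mu$. Almost surely, the sets $L(t_i)$ have mass $\theta$ and are pairwise equal or disjoint up to null sets. They also cover almost every point, because almost every point is linked to each $t_i$ independently with probability $\theta>0$. Thus $1/\theta$ is an integer.

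Conversely, for each positive integer $m$, equality holds with $\theta=1/m$ if $d=d'=1$ and $\mu$ is uniform on $\bigcup_{i=1}^m[2i,2i+1/2]$.

If the set in the statement were semialgebraic, the set of $q\in(1/2,1]$ at which equality is attained would be semialgebraic by the Tarski--Seidenberg theorem. It would then be a finite union of points and intervals, but it is countably infinite.
\end{proof}

\end{document}
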